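# The Approximation Threshold of Fully Dynamic Non-Monotone Submodular Maximization Is 1/4

Claude

*Autonomous unpublished manuscript*

## Abstract

Non-monotone submodular functions model cuts, diverse summaries and profits net of costs. We consider maximizing such a function under a cardinality constraint $k$ while elements are inserted and deleted. We give a randomized algorithm that maintains a $(1/4-\epsilon)$-approximate solution with $O_\epsilon(\log^2 n\log k)$ amortized oracle queries over $n$ updates. Earlier constant-factor algorithms needed a number of queries polynomial in $k$. We also prove that the ratio is optimal: a $(1/4+\epsilon)$-approximation requires $k^{\Omega(\epsilon^2)}$ amortized queries, already for $n=O_\epsilon(k)$. This lower bound holds for directed cut functions and a vacuous constraint. It therefore settles the unconstrained problem too, where no algorithm with subpolynomial update cost improves on a uniformly random set by a constant.

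## 1 Introduction

Many objectives with diminishing returns are not monotone. A summary gets worse when a redundant item is added, and a cut shrinks when too many vertices are placed on one side. The data behind these objectives also changes, so one would like to keep a good solution under insertions and deletions without recomputing it.

For *monotone* functions under a cardinality constraint, this task is well understood. Lattanzi, Mitrović, Norouzi-Fard, Tarnawski and Zadimoghaddam [LMN+20] maintain a $(1/2-\epsilon)$-approximation with polylogarithmically many queries per update (see also [Mon20, BBG+23a]). Chen and Peng [CP22] proved that any larger constant needs polynomially many queries. They asked whether such algorithms and hardness results extend to non-monotone functions.

Both directions have remained incomplete. The known algorithms for non-monotone functions spend $\mathrm{poly}(k)$ queries per update, which is no better than recomputation when $k$ is large. To our knowledge, no constant ratio was known with polylogarithmic cost, and no dynamic lower bound exploited non-monotonicity. Even without a constraint, it was unknown whether polylogarithmic cost suffices to beat the ratio $1/4$ of a uniformly random set.

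**Our contribution.** We determine the best ratio achievable with polylogarithmic, or even subpolynomial, update cost.

- For every $k$, we maintain a $(1/4-\epsilon)$-approximation with $2^{O(\epsilon^{-2}\log(1/\epsilon))}\log^2 n\log (2k)$ amortized queries (Theorem 5.3). Only currently active elements are queried.
- Every $(1/4+\epsilon)$-approximation needs $k^{\Omega(\epsilon^2)}$ amortized queries on a sequence of length $O_\epsilon(k)$, even if it knows the sequence in advance (Theorem 6.1).
- The lower bound applies to unconstrained maximization, so the threshold there is also exactly $1/4$.

**Related work.** Banihashem et al. [BBG+23b] gave the first dynamic algorithm for our problem, with ratio $1/8-\epsilon$ and $\tilde O_\epsilon(k^2)$ queries per update. They noted that their reduction would give ratio $1/10-\epsilon$ at polylogarithmic cost, given a suitable thresholding subroutine. The ratio has since been raised to about $0.277$, still at cost polynomial in $k$ [ICML26]. By Theorem 6.1, polynomial dependence on $k$ is unavoidable at that ratio. For matroids, polylogarithmic cost is known for monotone functions [BGH+26], and ratio $0.1921-\epsilon$ is known for non-monotone ones with $\tilde O_\epsilon(k^3)$ queries [GZZ26].

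Without a constraint, a random set gives $1/4$ [FMV11] and the optimal static ratio is $1/2$ [FMV11, BFNS15]. With at most $N$ active elements, Hajiaghayi [Haj26] recently maintained a $(1/4+\Omega(K^{-2}))$-approximate set with $\tilde O_K(N^{1/K})$ queries per update. He also estimated the optimal *value* within $\sqrt2-1-\epsilon$ at polylogarithmic cost. Our lower bound shows that the first advantage must decay polynomially in $K$, and that the second result cannot be extended to solutions.

Our data structure is built on the central idea of [LMN+20]. An element drawn at random from a large pool is hard to delete, so decisions can be arranged in levels with geometrically shrinking pools, each rebuilt at its own rate. We draw elements with probability inversely proportional to their gain, as Zhang, Tatti and Gionis [ZTG22] do for deletion-robust coresets.

Growing two disjoint solutions is a known route to ratio $1/4$, offline or in several passes [Kuh19, HCCW20, CK21]. We also use thresholding [BMKK14] and the enumeration of guesses about the optimum [HKMY22]. Our treatment of constant $k$ follows Alaluf et al. [AEF+20]. The main new algorithmic ingredient is a pricing scheme that achieves $1/4-\epsilon$ under the constraint in one pass, with no re-optimization at the end.

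The lower bound combines the tree-shaped update sequences of [CP22] with acyclic digraphs that have no large directed cut [ABG+07, AGG+23]. Its counting argument is in the spirit of the static $\Omega(N/\log N)$ bound of [LFKK22].

## 2 Preliminaries

A function $f:2^V\to\mathbb R_{\ge0}$ is *submodular* if $f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B\subseteq V$. Equivalently, the gain $f(e\mid S)=f(S\cup\{e\})-f(S)$ is non-increasing in $S\not\ni e$. Gains may be negative, and $f(\emptyset)$ may be positive. Non-negativity gives $f(A\cup B)\le f(A)+f(B)$. For disjoint $X,Y$ and any $O$, we have

$$f(O\cup X)+f(O\cup Y)\ \ge\ f(O)+f(O\cup X\cup Y)\ \ge\ f(O).\tag{1}$$

For weights $w$ on elements, $w(S)$ denotes $\sum_{e\in S}w(e)$.

**Dynamic model.** The set of *active* elements starts empty and undergoes $n\ge2$ insertions and deletions. A deleted element may be inserted again. The function and the updates are fixed independently of the algorithm's random bits. Let $\mathrm{OPT}_t$ be the maximum of $f$ over sets of at most $k$ elements active after update $t$. An $\alpha$-approximation outputs such a set $\mathrm{Sol}_t$ with $\mathbb E f(\mathrm{Sol}_t)\ge\alpha\,\mathrm{OPT}_t$ for every $t$.

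**Cost.** As in [CP22, BBG+23b, Haj26], cost means the number of queries to a value oracle for $f$. The amortized cost is the expected total divided by $n$. We do not charge for writing down the queried sets or the output.

## 3 Overview of the approach

This section is informal. We design a one-pass procedure, the *scanner*, and a data structure that decides in which order the scanner sees the elements.

**Two solutions with prices.** The scanner grows disjoint sets $X$ and $Y$, called *sides*, each of which has a price. An element joins the side on which its gain exceeds the price by the most, if there is one. Its gain becomes its weight $w(e)$. Suppose $f(\emptyset)=0$ and let $O$ be optimal. Then (1) leads to

$$f(O)\le 2w(X)+2w(Y)+\sum_{Z\in\{X,Y\}}\big(\text{prices that $O$ faced on side $Z$}-\text{prices that $Z$ paid}\big).$$

So we get ratio $1/4$ if each side pays as much as $O$ faces while holding only about $k$ elements. A fixed price does not guarantee this, because a tiny change of price can turn an overfull side into an almost empty one. The usual threshold analysis gives only $1/6$.

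**Prices that track the optimum.** Suppose we knew how many elements of $O$ have gone by. We could make the price of $Z$ proportional to the amount by which $|Z|$ is ahead of that count. This is a gradient step on the price [Zin03], and a quadratic potential gives both required properties. It suffices to know the count up to $\epsilon^2k$, so we split $O$ into at most $\epsilon^{-2}$ consecutive chunks.

There are too many possible times for the end of a chunk to try them all. We therefore cut the scan into *phases*, each of which collects a small amount, and guess only the phase in which each chunk ends. Such a phase may run far past its chunk, so we do not wait for it. It continues in the background as a *probe*, which certifies the rest of the chunk at the old prices. The next phase starts at once with lower prices. The number of guesses now depends only on $\epsilon$.

**Handling deletions.** The right guess depends on the order of the elements, so all guesses must share one order. The *mass* of an element is the total weight it would receive over all guesses if it came next. We choose the next element from a small random sample of the pool, with probability inversely proportional to its mass. Every sampled element then contributes the same expected mass. Deleting a small fraction of the pool therefore destroys a small fraction of the mass, for all guesses at once.

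**Handling insertions.** Level $j$ continues the scan of level $j+1$ until $O_\epsilon(2^j)$ elements remain. It is rebuilt every $2^j$ updates. A new element is scanned at the end of the order and moves to earlier levels as these are rebuilt.

## 4 The algorithm

Let $\epsilon\le1/100$ with $1/\epsilon$ an integer. We describe the algorithm for one scale $\gamma>0$, assuming that $f(e\mid\emptyset)\le\gamma$ for every inserted element. Appendix C removes this assumption. Set

$$H=6\epsilon^{-4},\qquad M=2H(H+1)^{1+\epsilon^{-2}}.$$

**Feeds.** The scanner receives a sequence of distinct elements, its *feed*. An element that is deleted after being fed is marked *stale*. It keeps the mark even if it is inserted again. Stale elements stay in the scanner's sets and count towards their sizes, but they are left out when gains are computed. That is, when $e$ is fed and $S$ is a set of earlier elements, the scanner uses the *measured gain*

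$$g(e\mid S)=f(e\mid S\setminus\{\text{currently stale elements}\}).$$

We write $\Delta$ for the set of stale elements at the time of output.

### 4.1 The scanner for $k\ge\epsilon^{-2}$

Set

$$b=\lceil\epsilon^2k\rceil\le2\epsilon^2k,\qquad \lambda=\frac{\gamma}{\epsilon k^2},\qquad U=\frac{\gamma}{\epsilon k},\qquad\beta=\epsilon^3\gamma .$$

A *script* is a word of length at most $H$ over the letters $\{\mathsf{commit},\mathsf{probe}\}$, with at most $\epsilon^{-2}$ probes. The scanner performs the following run for every script. Each letter gives one *phase*.

**Algorithm 1: Run(script)**

1. Set $X,Y\gets\emptyset$ and $s\gets0$, and let $I$ be the feed.
2. For each letter of the script:
   1. For $Z\in\{X,Y\}$, set $Z'\gets Z$ and $p_Z\gets\lambda\max\{0,|Z|-bs\}$. Set $\mathrm{load}\gets0$.
   2. While $\mathrm{load}<\beta$, *examine* the elements $e$ of $I$ in order, as follows.
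      - Compute $w_Z(e)=g(e\mid Z')$ for both sides. Let $Z$ maximize $w_Z(e)-p_Z$, with ties going to $X$.
      - If $w_Z(e)\ge p_Z$, *claim* $e$ for $Z$: add it to $Z'$ with weight $w(e)=w_Z(e)$, and add $w(e)+U$ to the load.
      - If the load has now reached $\beta$, call $e$ the *closing element* of the phase.
   3. If the letter is $\mathsf{commit}$, set $(X,Y)\gets(X',Y')$ and remove all examined elements from $I$. The claimed elements are *committed*.
   4. If the letter is $\mathsf{probe}$, set $s\gets s+1$ and remove from $I$ the claimed elements other than the closing element. The removed elements are *set aside*.

The phases run together in one pass, as a pipeline. A probe forwards every element that it does not set aside. A commit phase forwards exactly the elements after its closing element. Hence the initial values $X,Y,s$ of a phase are known when the first element reaches it. Whether $e$ is committed, and with what weight, is decided when $e$ is fed.

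The *mass* $W(e)$ is the sum of the weights of $e$ over the runs that commit it.

For a side $Z$, let $Z^k$ consist of its $k$ heaviest elements, or all of them if $|Z|\le k$. The scanner outputs the most valuable set $Z^k\setminus\Delta$ over all runs and both sides.

### 4.2 The scanner for $k<\epsilon^{-2}$

For each $\tau\in\{i\epsilon\gamma/k:i=0,1,\dots,1/\epsilon\}$, keep three disjoint sets $S_1,S_2,S_3$. A fed element $e$ joins the first $S_i$ with $|S_i|<k$ and $g(e\mid S_i)\ge\tau$, if there is one. It then gets weight $w(e)=g(e\mid S_i)$. Its mass $W(e)$ is the sum of its weights over all $\tau$.

For the output, the scanner tries, for each $\tau$, every set of at most $k$ active elements of $S_1\cup S_2\cup S_3$. It returns the best one.

### 4.3 The levels

Set

$$\eta=\epsilon/M,\qquad q=\lceil6/\eta\rceil,\qquad m_j=\left\lceil\eta^{-1}\log_2\frac{2(q+1)4^j}{\eta}\right\rceil .$$

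Each level $j\ge0$ holds a scanner state $\sigma_j$, whose feed is initially empty. Levels that have never been built need not be stored, so $n$ need not be known.

**Algorithm 2: Update number $t$**

1. If the update deletes $e$, mark $e$ stale in every $\sigma_j$ whose feed contains it.
2. Call Build-Level$(j)$ for every $j\ge0$ such that $2^j$ divides $t$, in decreasing order of $j$.
3. Let $\sigma$ be a copy of $\sigma_0$. Feed it, in any order, all active elements not yet in its feed. Return its output.

**Algorithm 3: Build-Level$(j)$**

1. Let $\sigma_j$ be a copy of $\sigma_{j+1}$, and let $A$ be the set of active elements not in its feed.
2. While $|A|>q2^j$, perform the following *step*:
   1. Draw $e_1,\dots,e_{m_j}$ from $A$ independently and uniformly.
   2. For each $i$, compute the mass $W_i$ that $e_i$ would get if it were fed to $\sigma_j$ next.
   3. If some $W_i$ is $0$, pick such an index $i$. Otherwise pick $i$ with probability proportional to $1/W_i$.
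   4. Feed $e_i$ to $\sigma_j$ and remove it from $A$.

## 5 Analysis of the algorithm

The first two theorems concern a single scale $\gamma$. They are proved in Appendices B and A, respectively.

**Theorem 5.1.** *Fix a time $t$ and a set $O$ of at most $k$ active elements with $f(O)\le\gamma$. The output at time $t$ consists of at most $k$ active elements, and its expected value is at least $f(O)/4-14\epsilon\gamma$.*

**Theorem 5.2.** *For every outcome of the random choices, the first $t$ updates use $M^{O(1)}\,t\log^2(2t)$ queries.*

Appendix C runs the scales in parallel and obtains the main result.

**Theorem 5.3.** *For every $\epsilon\in(0,1/4)$ and $k\ge1$, there is a fully dynamic $(1/4-\epsilon)$-approximation for maximizing a non-negative submodular function under cardinality constraint $k$. Its amortized number of queries is $2^{O(\epsilon^{-2}\log(1/\epsilon))}\log^2n\log(2k)$, and it queries only sets of active elements.*

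## 6 A matching lower bound

**Theorem 6.1.** *Let $0<\epsilon\le1/4$, $p=\lceil3/\epsilon\rceil^2$ and $k\ge2^p$. There is a sequence of at most $pk$ updates, with at most $k$ elements active at any time, that has the following property. Every randomized $(1/4+\epsilon)$-approximation has amortized cost at least*

$$\frac{k^{1/p}}{8p^5\ln k}$$

*on this sequence for some weighted directed cut function. This holds even if the algorithm knows the sequence in advance and may query inactive elements.*

The proof is in Appendix D. The active set consists of $p$ blocks of rapidly decreasing sizes. Each block has arcs into a hidden sparse subset of each larger block. The optimum leaves out the hidden subsets and cuts almost all arcs. Small blocks are replaced too often for the algorithm to learn their hidden subsets. In effect it can only choose a density for each block, and for suitable arc weights no choice cuts much more than a quarter.

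The constraint is vacuous in this instance. Combined with [Haj26], the theorem shows that the cost of a $(1/4+\epsilon)$-approximation for the unconstrained problem lies between $N^{\Omega(\epsilon^2)}$ and $N^{O(\sqrt\epsilon)}$, for fixed small $\epsilon$ and large $N$.

## 7 Conclusion and future work

At polylogarithmic update cost, the optimal ratio for non-monotone submodular maximization is $1/4$, with or without a cardinality constraint. Our algorithm is of theoretical interest, since its cost is exponential in $1/\epsilon$. It remains open to make this dependence polynomial, to find the exact exponent above $1/4$, and to determine the threshold for non-monotone functions over matroids.

## References

- [ABG+07] N. Alon, B. Bollobás, A. Gyárfás, J. Lehel, A. Scott. Maximum directed cuts in acyclic digraphs. *J. Graph Theory*, 2007.
- [AEF+20] N. Alaluf, A. Ene, M. Feldman, H. Nguyen, A. Suh. Optimal streaming algorithms for submodular maximization with cardinality constraints. ICALP 2020.
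- [AGG+23] J. Ai, S. Gerke, G. Gutin, A. Yeo, Y. Zhou. Bounds on maximum weight directed cut. arXiv:2304.10202.
- [BBG+23a] K. Banihashem, L. Biabani, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. Dynamic constrained submodular optimization with polylogarithmic update time. ICML 2023.
- [BBG+23b] Same authors. Dynamic non-monotone submodular maximization. NeurIPS 2023.
- [BFNS15] N. Buchbinder, M. Feldman, J. Naor, R. Schwartz. A tight linear time (1/2)-approximation for unconstrained submodular maximization. *SIAM J. Comput.*, 2015.
- [BGH+26] K. Banihashem, S. Goudarzi, M. Hajiaghayi, P. Jabbarzade, M. Monemizadeh. From linear to polylogarithmic: dynamic submodular maximization over matroids. arXiv:2610.35131.
- [BMKK14] A. Badanidiyuru, B. Mirzasoleiman, A. Karbasi, A. Krause. Streaming submodular maximization: massive data summarization on the fly. KDD 2014.
- [CK21] Y. Chen, A. Kuhnle. Approximation algorithms for size-constrained non-monotone submodular maximization in deterministic linear time. arXiv:2104.06873.
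- [CP22] X. Chen, B. Peng. On the complexity of dynamic submodular maximization. STOC 2022.
- [FMV11] U. Feige, V. Mirrokni, J. Vondrák. Maximizing non-monotone submodular functions. *SIAM J. Comput.*, 2011.
- [GZZ26] Y. Gao, J. Zhang, Z. Zhang. Improved fully dynamic submodular maximization under matroid constraints. AAAI 2026.
- [Haj26] M. Hajiaghayi. Fully dynamic unconstrained submodular maximization. arXiv:2610.38865.
- [HCCW20] K. Han, Z. Cao, S. Cui, B. Wu. Deterministic approximation for submodular maximization over a matroid in nearly linear time. NeurIPS 2020.
- [HKMY22] C.-C. Huang, N. Kakimura, S. Mauras, Y. Yoshida. Approximability of monotone submodular function maximization under cardinality and matroid constraints in the streaming model. *SIAM J. Discrete Math.*, 2022.
- [ICML26] Improved dynamic algorithm for non-monotone submodular maximization under cardinality constraint. ICML 2026, icml.cc/virtual/2026/poster/61154.
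- [Kuh19] A. Kuhnle. Interlaced greedy algorithm for maximization of submodular functions in nearly linear time. NeurIPS 2019.
- [LFKK22] W. Li, M. Feldman, E. Kazemi, A. Karbasi. Submodular maximization in clean linear time. NeurIPS 2022.
- [LMN+20] S. Lattanzi, S. Mitrović, A. Norouzi-Fard, J. Tarnawski, M. Zadimoghaddam. Fully dynamic algorithm for constrained submodular optimization. NeurIPS 2020; corrected version arXiv:2006.04704v2.
- [Mon20] M. Monemizadeh. Dynamic submodular maximization. NeurIPS 2020.
- [MU05] M. Mitzenmacher, E. Upfal. *Probability and Computing*. Cambridge University Press, 2005.
- [Zin03] M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML 2003.
- [ZTG22] G. Zhang, N. Tatti, A. Gionis. Coresets remembered and items forgotten: submodular maximization with deletions. ICDM 2022.

## A Query complexity

**Observation A.1.** *A phase claims at most $b$ elements, of total weight at most $2\gamma$. For either scanner and any feed, masses are non-negative and sum to at most $M\gamma$. Feeding an element costs at most $2M$ queries, and so does producing the output.*

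*Proof.* Every weight lies in $[0,\gamma]$, because prices and thresholds are non-negative and $g(e\mid S)\le f(e\mid\emptyset)\le\gamma$.

Before the last claim of a phase, its load is below $\beta$. So the phase claims at most $\lceil\beta/U\rceil=\lceil\epsilon^4k\rceil\le b$ elements, of total weight at most $\beta+\gamma\le2\gamma$. There are at most $(H+1)^{1+\epsilon^{-2}}$ scripts, hence at most $M/2$ phases in all. Each phase makes at most four queries per element, and the output takes two queries per script.

For $k<\epsilon^{-2}$, the total mass is at most $3k(1+1/\epsilon)\gamma\le M\gamma$. Feeding costs at most $6(1+1/\epsilon)\le M$ queries, and the output costs at most $(1+1/\epsilon)8^k\le M$. ∎

Let $t_j$ be the largest multiple of $2^j$ that is at most $t$. At time $t$, level $j$ was last built at time $t_j$, where $t_j=0$ means that it was never built.

**Lemma A.2.** *A call to Build-Level$(j)$ performs at most $(q+1)2^j$ steps.*

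*Proof.* Let $t$ be the time of the call. Since $2^j$ divides $t$, we have $t-t_{j+1}\le2^j$. Just after level $j+1$ was built, at most $q2^{j+1}$ active elements were missing from its feed. The same holds at time $0$. So $A$ starts with at most $q2^{j+1}+2^j$ elements, and the loop stops at $q2^j$. ∎

*Proof of Theorem 5.2.* Level $j$ is built at most $t/2^j$ times, and only if $j\le\log_2t$. A step costs at most $2M(m_j+1)$ queries. Level $0$ is built after every update, so line 3 of Algorithm 2 costs at most $2M(q+1)$ queries. The total is at most

$$2M(q+1)\,t\Big(1+\sum_{j\le\log_2t}(m_j+1)\Big)=M^{O(1)}\,t\log^2(2t).\qquad∎$$

## B Approximation analysis

Fix $t$ and $O$ as in Theorem 5.1, and consider the state $\sigma$ that produces the output. Its feed lists the elements chosen by the last build of each level, in decreasing order of $j$. These are followed by the elements from line 3 of Algorithm 2.

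Every active element is in the feed. In particular $O$ is, although reinserted elements of $O$ may be stale. Every fed element outside $\Delta$ is active, so the output is feasible. For the same reason, all queries involve only active elements.

### B.1 Little mass becomes stale

**Lemma B.1.** $\mathbb E\,W(\Delta)\le2\epsilon\gamma$.

*Proof.* Let $D_j$ be the set of elements deleted during $(t_j,t]$. This set is not random, and $|D_j|<2^j$. An element fed in the last build of level $j$ lies in $\Delta$ exactly when it lies in $D_j$. Elements fed in line 3 are not stale.

Consider a step of that build, and condition on everything before it. Let $e$ be the element it feeds, and let $R$ be the number of indices $i$ with $e_i\in D_j$. Since $|A|>q2^j$, the variable $R$ is binomial with mean at most $m_j/q\le\eta m_j/6$. We use the Chernoff bound $\Pr[R\ge x]\le2^{-x}$ for $x\ge6\,\mathbb ER$ [MU05, Theorem 4.4]. It gives $\Pr[R\ge\eta m_j]\le2^{-\eta m_j}$.

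Now condition on the sample too. If some $W_i=0$, then $W(e)=0$. Otherwise, with $C=\sum_i1/W_i$,

$$\mathbb E[W(e)]=\frac{m_j}{C},\qquad\mathbb E[W(e)\mathbf 1_{e\in D_j}]=\frac RC .$$

In all cases $W(e)\le M\gamma$. Averaging over the sample,

$$\mathbb E[W(e)\mathbf 1_{e\in D_j}]\le\eta\,\mathbb E[W(e)]+2^{-\eta m_j}M\gamma .$$

Sum this over the at most $(q+1)2^j$ steps of each level, where a step that does not occur contributes zero. The total mass of the feed is at most $M\gamma$, and $(q+1)2^j2^{-\eta m_j}\le\eta2^{-j-1}$. Hence $\mathbb E\,W(\Delta)\le2\eta M\gamma=2\epsilon\gamma$. ∎

The rest of the analysis is deterministic. We prove the following lemma, which together with Lemma B.1 gives Theorem 5.1.

**Lemma B.2.** *For every outcome of the random choices, the output has value at least $f(O)/4-12\epsilon\gamma-W(\Delta)$.*

We first relate measured gains to true values. For a set $S$ of fed elements, let $S^{<e}$ denote those that were fed before $e$.

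**Lemma B.3.** *Let $S$ be a set of fed elements. For each $e\in S$, let $u(e)=g(e\mid T_e)$ for some set $T_e$ of elements fed before $e$.*

*(a) If $T_e\subseteq S^{<e}$ for all $e\in S$, then $f(S)\le f(\emptyset)+u(S)$.*

*(b) If $T_e\supseteq S^{<e}$ for all $e\in S$, then $f(S\setminus\Delta)\ge f(\emptyset)+u(S\setminus\Delta)$.*

*Proof.* The elements that were stale when $e$ was fed all lie in $\Delta$. By submodularity,

$$f(e\mid T_e)\le u(e)\le f(e\mid T_e\setminus\Delta).$$

In (a) this gives $f(e\mid S^{<e})\le u(e)$, which we sum over $S$. In (b) it gives $f(e\mid S^{<e}\setminus\Delta)\ge u(e)$, which we sum over $S\setminus\Delta$. ∎

### B.2 Proof of Lemma B.2 for $k\ge\epsilon^{-2}$

In any run, a commit phase removes a prefix of $I$. So elements are committed in feed order, and each $e\in Z$ has weight $g(e\mid Z^{<e})\le W(e)$. Lemma B.3(b) gives

$$f(Z^k\setminus\Delta)\ge f(\emptyset)+w(Z^k)-W(\Delta).$$

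It therefore suffices to find a script and a side with

$$f(\emptyset)+w(Z^k)\ge f(O)/4-12\epsilon\gamma.\tag{2}$$

**Choosing the script.** Split $O$, in feed order, into chunks $O_1,\dots,O_r$ of size $b$, where the last may be smaller. Then $r\le\epsilon^{-2}$ and $br\le k+b\le3k/2$.

What a phase examines and claims depends only on the earlier letters. So we can choose the letters one at a time. As long as $s<r$ and $w(X)+w(Y)<\gamma$, append a letter by this rule:

- choose $\mathsf{commit}$ if the next phase has a closing element that comes no later than the last element of $O_{s+1}$;
- choose $\mathsf{probe}$ otherwise.

By Observation A.1, $w(X)+w(Y)\le3\gamma$ throughout.

For a side $Z$, let $P_Z$ be the sum over $e\in Z$ of the price $p_Z$ at which $e$ was committed. Let $Q_Z$ be the sum of $b\,p_Z$ over the probes so far. Put $a_Z=\max\{0,|Z|-bs\}/k$.

**Claim B.4.** *Initially and after every phase, each side satisfies $a_Z<1/4$ and*

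$$Q_Z-P_Z\le4\epsilon\gamma-\frac{\gamma a_Z^2}{2\epsilon}.\tag{3}$$

*Proof.* Let $x=|Z|-bs$ and $\Phi(x)=\frac\lambda2\max\{0,x\}^2$. Then $p_Z=\Phi'(x)$ at the start of each phase. Since $\Phi'$ is $\lambda$-Lipschitz,

$$\Phi(x+y)\le\Phi(x)+\Phi'(x)\,y+\tfrac\lambda2y^2\quad\text{for all }y.$$

A commit phase changes $x$ by the number $y\in[0,b]$ of elements it adds to $Z$. A probe changes $x$ by $y=-b$. In both cases $y^2\le b|y|$. Summing over the phases so far,

$$\frac{\gamma a_Z^2}{2\epsilon}=\Phi(x)\le P_Z-Q_Z+\frac{\lambda b}2(|Z|+bs)\le P_Z-Q_Z+\epsilon\gamma(a_Z+3).$$

The last step uses $\lambda b/2\le\epsilon\gamma/k$ and $|Z|+bs\le a_Zk+2bs\le(a_Z+3)k$.

Since $P_Z\le w(Z)\le3\gamma$ and $Q_Z\ge0$, we get $a_Z^2\le6\epsilon+2\epsilon^2(a_Z+3)$. For $\epsilon\le1/100$ this forces $a_Z<1/4$, and (3) follows. ∎

By the claim, all prices are at most $\lambda k=U$, and

$$|Z|\le(1+a_Z+2\epsilon^2)k\le2k.\tag{4}$$

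Each chosen commit phase has load at least $\beta$. Their total load is

$$w(X)+w(Y)+U(|X|+|Y|)\le3\gamma+4\gamma/\epsilon\le5\gamma/\epsilon .$$

So there are at most $5\epsilon^{-4}$ commit phases, and at most $r\le\epsilon^{-2}$ probes. The construction therefore stops, and the resulting word is a script.

Suppose it stops with $w(X)+w(Y)\ge\gamma$. Then some side has weight at least $\gamma/2$. By (4), that side has $w(Z^k)\ge\gamma/4\ge f(O)/4$, which proves (2). From now on, assume that it stops with $s=r$.

**Every element of $O$ is tested.** Let *round $i$* consist of the phases that start with $s=i-1$. It ends with the $i$-th probe, whose prices we call $p_X^i$ and $p_Y^i$. Prices do not decrease within a round, so these are the largest prices of round $i$. Note that $Q_Z=b\sum_ip_Z^i$.

**Claim B.5.** *Every $o\in O_i$ satisfies at least one of the following:*

1. *some probe sets it aside;*
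2. *a phase of round $i$ commits it;*
3. *a phase of round $i$ examines it and does not claim it.*

*Proof.* Suppose $o$ is never set aside. The commit phases of earlier rounds close no later than the last element of $O_{i-1}$, so they do not examine $o$. Thus $o\in I$ when round $i$ starts.

If a commit phase of round $i$ examines $o$, then case 2 or case 3 holds. Otherwise $o\in I$ when the $i$-th probe starts. By our rule, this probe does not close at or before the last element of $O_i$. So it examines $o$, and $o$ is not its closing element. As $o$ is not set aside, it is not claimed. ∎

For each $o\in O$, fix one applicable case and the phase it refers to. Let $w_X(o)$ and $w_Y(o)$ be the gains measured in that phase.

**Upper-bounding $f(O)$.** Let $Z^*$ be the final side $Z$ together with the elements set aside after being claimed for $Z$. An element leaves $I$ once it is committed or set aside. Hence $X^*\cap Y^*=\emptyset$, and each element of these sets has a weight $w(e)$ from the phase that removed it.

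Whenever a phase examines an element $e$, its current set $Z'$ is contained in $(Z^*)^{<e}$. Indeed, previously committed elements precede all of $I$. Elements claimed earlier in the same phase are not closing, so they are committed or set aside.

We can thus apply Lemma B.3(a) to $O\cup Z^*$, using $w(e)$ on $Z^*$ and $w_Z(o)$ on $O\setminus Z^*$. Together with (1), this yields

$$f(O)\le2f(\emptyset)+w(X^*)+w(Y^*)+\sum_{o\in O}c(o),\qquad c(o):=\sum_{Z:\,o\notin Z^*}w_Z(o).\tag{5}$$

Suppose the phase fixed for $o$ claims it for $Z$, and let $\bar Z$ be the other side. The choice of side gives $c(o)=w_{\bar Z}(o)\le p_{\bar Z}+(w(o)-p_Z)$, with the prices of that phase. Since prices are non-negative, the three cases for $o\in O_i$ give:

1. $c(o)\le w(o)+U$;
2. $c(o)\le p_X^i+p_Y^i+(w(o)-p_Z)$;
3. $c(o)\le p_X^i+p_Y^i$.

We now add up these bounds.

- The set-aside elements have total load at most $r\beta\le\epsilon\gamma$. Their weights in (5) and the terms of case 1 therefore contribute at most $2\epsilon\gamma$ together.
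- The surplus $w(e)-p_Z$ of a committed element is non-negative, and the surpluses on side $Z$ sum to $w(Z)-P_Z$.
- Since $|O_i|\le b$, the terms $p_Z^i$ sum to at most $Q_Z$.

Thus

$$f(O)\le2f(\emptyset)+2\epsilon\gamma+\sum_{Z\in\{X,Y\}}\big(2w(Z)+Q_Z-P_Z\big).\tag{6}$$

**Trimming the sides.** By (4), passing from $Z$ to $Z^k$ discards at most an $a_Z+2\epsilon^2$ fraction of the elements, namely the lightest ones. So $w(Z)\le w(Z^k)+3\gamma(a_Z+2\epsilon^2)$. Using (3) and $6a-a^2/(2\epsilon)\le18\epsilon$,

$$2w(Z)+Q_Z-P_Z\le2w(Z^k)+(18\epsilon+12\epsilon^2+4\epsilon)\gamma\le2w(Z^k)+23\epsilon\gamma.$$

Now (6) gives $f(O)\le2f(\emptyset)+2w(X^k)+2w(Y^k)+48\epsilon\gamma$. Since $f(\emptyset)\ge0$, one of the two sides satisfies (2). ∎

### B.3 Proof of Lemma B.2 for $k<\epsilon^{-2}$

Take the largest threshold $\tau$ with $k\tau\le f(O)/4$. Then $k\tau\ge f(O)/4-\epsilon\gamma$. Let $v$ be the value of the output plus $W(\Delta)$. By Lemma B.3(b), $v\ge f(\emptyset)+w(S_i)$ for each $i$. If some $|S_i|=k$, then $v\ge k\tau$ and we are done.

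Otherwise, let $O'=O\setminus(S_1\cup S_2\cup S_3)$. Each $o\in O'$ had measured gain below $\tau$ on all three sets. Lemma B.3(a) gives $f(O'\cup S_i)\le v+k\tau$. Two applications of (1) give

$$\sum_{i=1}^3f(O'\cup S_i)\ge f(O')+f(O'\cup S_1\cup S_2)+f(O'\cup S_3)\ge2f(O').$$

The scanner also tries the set $O\setminus O'$. Hence

$$f(O)\le f(O\setminus O')+f(O')\le v+\tfrac32\big(v+f(O)/4\big),$$

which rearranges to $v\ge f(O)/4$. ∎

## C Combining the scales

*Proof of Theorem 5.3.* As in [LMN+20], we run one instance for each scale $\gamma=2^i$, $i\in\mathbb Z$, created when it is first needed. An instance receives only the updates of elements with

$$\epsilon\gamma/k\le f(e\mid\emptyset)\le\gamma,$$

and it counts only those updates. Its input is thus fixed in advance. It stores its latest output and the value of that output. We return the best stored output, or $\emptyset$ if that is better.

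Each update reaches at most $1+\log_2(k/\epsilon)$ instances. The query bound follows from Theorem 5.2 and $M=2^{O(\epsilon^{-2}\log(1/\epsilon))}$.

Fix $t$ with $\mathrm{OPT}_t>0$, and take the scale with $\mathrm{OPT}_t\le\gamma<2\,\mathrm{OPT}_t$. Every active element has $f(e\mid\emptyset)\le f(\{e\})\le\gamma$. Obtain $O$ from an optimal solution by dropping the elements with $f(e\mid\emptyset)<\epsilon\gamma/k$. By submodularity and feasibility,

$$\mathrm{OPT}_t-\epsilon\gamma\le f(O)\le\gamma .$$

All elements of $O$ are active in this instance. If the instance has not been created, then $O=\emptyset$, which is itself a candidate. By Theorem 5.1,

$$\mathbb Ef(\mathrm{Sol}_t)\ge\frac{\mathrm{OPT}_t-\epsilon\gamma}4-14\epsilon\gamma\ge\Big(\frac14-29\epsilon\Big)\mathrm{OPT}_t .$$

Running the algorithm with $1/\lceil29/\epsilon\rceil$ in place of $\epsilon$ completes the proof. ∎

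## D Proof of the lower bound

Let $h=\lceil3/\epsilon\rceil\ge12$, so that $p=h^2$. For $1\le j<i\le p$, define

$$c_{ij}=\max\{0,h-(i-j)\},\qquad\Lambda=\sum_{j<i}c_{ij},\qquad a_{ij}=c_{ij}/\Lambda .$$

Since $\Lambda=\sum_{\ell=1}^{h-1}(h-\ell)(p-\ell)$, we have $h^4/4\le h^2(h-1)^2/2\le\Lambda\le h^4/2$.

Weighted acyclic digraphs with the following property are known [ABG+07, AGG+23]. We include a short proof for these weights.

**Lemma D.1.** *Every $x\in[0,1]^p$ satisfies $\sum_{j<i}a_{ij}x_i(1-x_j)\le1/4+1/h$.*

*Proof.* Put $y_i=2x_i-1\in[-1,1]$, so that $4x_i(1-x_j)=1+(y_i-y_j)-y_iy_j$. The differences $y_i-y_j$ with $i-j=\ell$ telescope to at most $2\ell$. Hence

$$\sum_{j<i}c_{ij}(y_i-y_j)\le\sum_{\ell=1}^{h-1}2\ell(h-\ell)\le h^3/3.$$

Next, $c_{ij}$ is the number of intervals of $h$ consecutive integers that contain both $i$ and $j$. If $J$ is the intersection of such an interval with $\{1,\dots,p\}$, then

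$$-\sum_{i,j\in J,\ j<i}y_iy_j=\frac12\sum_{i\in J}y_i^2-\frac12\Big(\sum_{i\in J}y_i\Big)^2\le\frac{|J|}2 .$$

Each index lies in $h$ intervals, so $-\sum_{j<i}c_{ij}y_iy_j\le ph/2=h^3/2$. The sum in the lemma is therefore at most $1/4+h^3/(4\Lambda)\le1/4+1/h$. ∎

*Proof of Theorem 6.1.*

**The updates.** Let $d=\lfloor(k/2)^{1/(p-1)}\rfloor$ and $L=d^{p-1}\le k/2$. Since $k\ge2^p$, we have $d\ge2$ and $d\ge k^{1/p}/2$.

Take the complete $d$-ary tree with depths $1,\dots,p$, which has $L$ leaves. A node $v$ at depth $i$ owns a block $V_v$ of $d^{p-i}$ elements, and the blocks are disjoint. Traverse the tree depth first. Insert $V_v$ on entering $v$ and delete it on leaving.

There are $n=2pL\le pk$ updates, and at most $2L\le k$ elements are active at once. Call the moment just after the block of a leaf $z$ is inserted *time $z$*. The active blocks are then those on the path from the root to $z$.

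**The function.** Let $\delta=h^{-3}$. For every node $v$ and every element $e$ owned by a proper ancestor of $v$, draw an independent bit $\xi_{v,e}$ with mean $\delta$. Write $x_v(S)=|S\cap V_v|/|V_v|$ and define

$$f_\xi(S)=\sum_{(v,u)}a_{ij}\;x_v(S)\;\frac1{\delta|V_u|}\sum_{e\in V_u\setminus S}\xi_{v,e}.$$

The sum is over nodes $v$ and their proper ancestors $u$, with $i$ the depth of $v$ and $j$ the depth of $u$.

This is the cut function of a digraph with non-negative weights, which has an arc from each element of $V_v$ to $e$ whenever $\xi_{v,e}=1$. So it is non-negative and submodular. For a set that is active at time $z$, only pairs on the path to $z$ contribute.

All values of $f_\xi$ are multiples of $1/(\Lambda L^2)$ and are at most $L/\delta$. Hence all oracle answers lie in a fixed set of size at most $1+\Lambda h^3L^3\le h^7L^3\le L^4$. The last step uses $L\ge2^{h^2-1}\ge h^7$.

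**The optimum is large.** Fix a leaf $z$. Let $O$ consist of the active elements $e$ such that $\xi_{v,e}=0$ for all path nodes $v$ below the owner of $e$.

For a pair $(v,u)$ on the path, every $e\in V_u$ with $\xi_{v,e}=1$ lies outside $O$. So the inner sum in $f_\xi(O)$ equals $\sum_{e\in V_u}\xi_{v,e}$, which has mean $\delta|V_u|$. It is independent of $x_v(O)$, which depends only on bits of elements of $V_v$. Also $\mathbb E\,x_v(O)\ge1-p\delta=1-1/h$. As the $a_{ij}$ sum to one,

$$\mathbb E_\xi\,\mathrm{OPT}_z\ge1-1/h.\tag{7}$$

**Fixed outputs are poor.** Fix the random bits of the algorithm. A *transcript* $\theta$ is the list of all oracle answers in a complete execution, and $|\theta|$ is its length. The update sequence is fixed, so the possible transcripts form a prefix-free set. Kraft's inequality gives

$$\sum_\theta L^{-4|\theta|}\le1.\tag{8}$$

A transcript determines the output $S_z(\theta)$ at each time $z$. For a fixed $\theta$, consider the following function of $\xi$:

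$$G_\theta(\xi)=\frac1L\sum_zf_\xi(S_z(\theta))-\frac14-\frac1h .$$

It is affine in the bits. Applying Lemma D.1 to the densities $x_v(S_z(\theta))$ along each path gives $\mathbb E_\xi G_\theta\le0$.

For depths $j<i$, there are $d^{i-1}d^{p-j}=Ld^{i-j}$ bits $\xi_{v,e}$ with $v$ at depth $i$ and $e$ owned at depth $j$. A $d^{-(i-1)}$ fraction of the leaves lie in the subtree of $v$. So each such bit has a coefficient between $0$ and $a_{ij}/(\delta Ld^{i-j})$. The squares of all coefficients sum to at most

$$\sum_{j<i}\frac{a_{ij}^2}{\delta^2Ld^{i-j}}\le\frac1{\delta^2Ld}.$$

Hoeffding's lemma states that $\mathbb E\exp(s(B-\mathbb EB))\le\exp(s^2/8)$ for a random bit $B$ and real $s$. By independence, for every $\rho>0$,

$$\mathbb E_\xi\exp(\rho\,G_\theta)\le\exp\Big(\frac{\rho^2}{8\delta^2Ld}\Big).\tag{9}$$

**Few queries do not help.** Let $\Theta=\Theta(\xi)$ be the transcript that actually occurs. For every $\xi$,

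$$L^{-4|\Theta|}\exp(\rho\,G_\Theta(\xi))\le\sum_\theta L^{-4|\theta|}\exp(\rho\,G_\theta(\xi)).$$

Take expectations. Use (8) and (9) on the right and Jensen's inequality on the left. This gives

$$\rho\,\mathbb EG_\Theta-4\ln L\cdot\mathbb E|\Theta|\le\frac{\rho^2}{8\delta^2Ld}.$$

The inequality remains true after averaging over the random bits of the algorithm.

By (7) and $\epsilon\ge3/h$, a $(1/4+\epsilon)$-approximation has

$$\mathbb EG_\Theta\ge\Big(\frac14+\epsilon\Big)\Big(1-\frac1h\Big)-\frac14-\frac1h\ge\frac1h .$$

Choosing $\rho=4\delta^2Ld/h$, we obtain

$$4\ln L\cdot\mathbb E|\Theta|\ge\frac{2\delta^2Ld}{h^2}=\frac{2Ld}{p^4}.$$

Divide by $n=2pL$. For some $\xi$, the amortized cost is at least

$$\frac d{4p^5\ln L}\ge\frac{k^{1/p}}{8p^5\ln k}.\qquad∎$$
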